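\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode,tabularx}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{restated}{Theorem~\ref{thm:majority}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\operatorname{\mathbb E}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\iu}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\ceil}[1]{\lceil#1\rceil}
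\newcommand{\Ph}{\mathcal P}
\newcommand{\Test}{\operatorname{Test}}
\newcommand{\Fit}{\operatorname{Fit}}

\title{Learning Polynomial Threshold Circuits from Nonadaptive Queries
in Every Constant Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $d\geq1$. We show that a majority of $s$ polynomial threshold functions
of degree $d$ on $\{\pm1\}^n$ can be learned to error $\eps$ under the
uniform distribution, from nonadaptive membership queries, in time
\[
  \exp\bigl((\log(ns/\eps))^{O_d(1)}\bigr).
\]
This covers intersections of polynomially many quadratic threshold
functions, and depth-three majority circuits of constant bottom fan-in.
Exponential lower bounds for these circuits date from the early 1990s. To our
knowledge, no $2^{o(n)}$-time learner was known for $d\geq2$.
We also learn degree-$d$ threshold functions agnostically, to error
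$\mathrm{opt}+\eps$, in time quasipolynomial in $n/\eps$.
Both results follow from an improper Goldreich--Levin theorem for real
polynomial phases, whose proof uses no inverse theorem. The results for
threshold gates extend to Gaussian inputs.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

A \emph{polynomial threshold function} (PTF) of degree $d$ on $\{\pm1\}^n$
is a function $\sgn P$, where $P$ is a real polynomial of degree at most $d$
and $\sgn0=1$. The coefficients of $P$ are unrestricted. We study circuits of
the form
\begin{equation}
\label{eqn:class}
  c(x)=\sgn\Bigl(a_0+\sum_{i\geq1}a_ic_i(x)\Bigr),
  \qquad a_i\in\mathbb Z,\qquad \sum_{i\geq0}|a_i|\leq s.
\end{equation}
Each gate $c_i$ takes values in $\{\pm1\}$. It is either a degree-$d$ PTF or a
symmetric function of at most $s$ conjunctions of at most $d$ literals each.
We call \eqref{eqn:class} a \emph{degree-$d$ majority circuit of weight $s$}.
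Examples include intersections of $s/2$ PTFs and majorities of degree-$d$
polynomials modulo a fixed integer, prime or not, of suitable size.

Multiparty communication complexity gives exponential lower bounds for these
circuits when $d$ is constant \cite{BNS92,HG91,Nis93}. The lower bounds are
natural proofs, and natural proofs often lead to learning algorithms.
Carmosino, Impagliazzo, Kabanets, and Kolokolova \cite{CIKK16} used this
connection to learn $\mathsf{AC}^0[p]$ with queries in quasipolynomial time.
Their reduction needs a class that contains $\mathsf{AC}^0[p]$, so it does not
apply to \eqref{eqn:class}. Karchmer \cite[Question~2]{Kar24a} asks which
learning algorithms follow from the communication lower bounds. We show that
the circuits \eqref{eqn:class} are learnable in the same sense as
$\mathsf{AC}^0[p]$: with membership queries, under the uniform distribution,
in quasipolynomial time.

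We also allow arbitrary labels. In the \emph{agnostic} model, a query at $x$
returns an independent random sign whose mean is an unknown number
$f(x)\in[-1,1]$. Deterministic labels are the case $f(x)\in\{\pm1\}$.
For a classifier $c$, the probability of disagreeing with the label at a
uniform point is $\err(c)=(1-\E[fc])/2$. An algorithm is \emph{nonadaptive} if
its query locations do not depend on the answers.

\subsection{Main result and related work}

In the following statements, $n\geq2$, $0<\eps\leq1/2$, and the constant $C_d$
depends only on $d$.

\begin{theorem}[Majorities of polynomial thresholds]
\label{thm:majority}
Fix $d\geq1$. There is a randomized algorithm which, given $n,s,\eps$ and
membership queries to a degree-$d$ majority circuit $c$ of weight $s$, outputs
a circuit $c'$ such that
\[
  \Pr_x[c'(x)\neq c(x)]\leq\eps
\]
with probability at least $9/10$. The queries are nonadaptive. Their number
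and the running time are at most $\exp((\log(ns/\eps))^{C_d})$.
\end{theorem}

For a bounded number of gates, no assumption on the labels is needed.

\begin{theorem}[Agnostic learning]
\label{thm:agnostic}
Fix $d\geq1$, and let $\mathcal C$ consist of all Boolean functions of $t$
PTFs of degree $d$. There is a randomized algorithm which, given $n,t,\eps$
and arbitrary labels, outputs a circuit $c'$ such that
\[
  \err(c')\leq\min_{c\in\mathcal C}\err(c)+\eps
\]
with probability at least $9/10$. The queries are nonadaptive. Their number
and the running time are at most $\exp((t+\log(n/\eps))^{C_d})$.
\end{theorem}

Both theorems come from one approximation result. A \emph{degree-$d$ phase}
is a function $\exp(\iu P)$, where $P$ is a real polynomial of degree at most
$d$.

\begin{theorem}[Approximation against all phases]
\label{thm:phases}
Fix $d\geq1$. There is a randomized algorithm which, given $n,\eps$ and labels
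with mean $f$, outputs a circuit $h\colon\{\pm1\}^n\to[-1,1]$. With
probability at least $9/10$,
\[
  \bigl|\E[(f-h)\bar g]\bigr|\leq\eps
  \quad\text{for every degree-$d$ phase $g$},
  \qquad\text{and}\qquad
  \bigl|\E[(f-h)\sgn h]\bigr|\leq\eps.
\]
The queries are nonadaptive. Their number and the running time are at most
$\exp((\log(n/\eps))^{C_d})$.
\end{theorem}

Our interest is in $d\geq2$. The closest earlier result that we know for this
range is due to Karchmer \cite{Kar24b}. It uses queries to learn circuits with
sublinearly many PTF gates agnostically, in time roughly $2^{n-n/(d+1)}$.
Those circuits may have any depth, so the two classes are incomparable.
A single PTF of constant degree can be learned agnostically from random
examples in time $n^{\poly(1/\eps)}$, by polynomial regression
\cite{KKMS08,DHK10}. That bound is better than ours for constant $\eps$, but
it is exponential for $\eps=1/n$. Low-degree regression does not handle
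\eqref{eqn:class} even at constant error, since the class contains parity.
For recent work on intersections of quadratic threshold functions, see
\cite{DKM26}.

More is known in degree one. Jackson \cite{Jac97} learns majorities of
parities with queries in polynomial time. Gopalan, Klivans, and Meka
\cite{GKM12} learn functions of $t$ halfspaces with queries in time
$O((nt/\eps)^{t+1})$. Alman, Patel, and Servedio \cite{APS26} give a
subexponential distribution-free algorithm for constant $t$. The power of
queries for agnostic learning of halfspaces was raised in \cite{GKK08}.
Under the Gaussian distribution, Diakonikolas, Kane, Kontonis, Tzamos, and
Zarifis \cite{DKKTZ24} obtain time $\poly(n)2^{\poly(1/\eps)}$, and they leave
open a lower bound for improper learners. Section~\ref{sec:gaussian} shows
that exponential dependence on $1/\eps$ can be avoided in every constant
degree, at a quasipolynomial cost in $n$.

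Theorem~\ref{thm:phases} is related to the Goldreich--Levin theorem
\cite{GL89,KM93} and its quadratic and cubic versions over finite fields
\cite{TW14,KLT23,BC25,ADGG26}. Those algorithms return a correlated
polynomial, and \cite{ADGG26} learns low-weight thresholds of quadratic phases
over $\mathbb F_2$ in polynomial time. We return a general circuit. In
exchange, the coefficients of the phases may be arbitrary real numbers, which
is what lets us treat threshold gates. Table~\ref{tab:comparison} summarizes
these comparisons.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\caption{Selected learning bounds for fixed $d$. The input distribution is
uniform unless stated otherwise.}
\label{tab:comparison}
\begin{tabularx}{\textwidth}{|l|l|X|}
\hline
Source & Running time & Class and model\\
\hline
\cite{Jac97} & $\poly(ns/\eps)$ & Majorities of parities; queries.\\
\cite{GKM12} & $O((nt/\eps)^{t+1})$ & Functions of $t$ halfspaces; queries.\\
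\cite{DKKTZ24} & $\poly(n)2^{\poly(1/\eps)}$
  & One halfspace; agnostic; Gaussian; queries.\\
\cite{ADGG26} & $\poly(ns/\eps)$
  & Majorities of quadratics over $\mathbb F_2$; queries.\\
\cite{KKMS08,DHK10} & $n^{\poly(1/\eps)}$
  & One PTF; agnostic; random examples.\\
\cite{Kar24b} & about $2^{n-n/(d+1)}$
  & Sublinearly many PTF gates; agnostic; queries.\\
\hline
Theorem~\ref{thm:majority} & $\exp((\log(ns/\eps))^{C_d})$
  & Majorities of PTFs; nonadaptive queries.\\
Theorem~\ref{thm:agnostic} & $\exp((t+\log(n/\eps))^{C_d})$
  & Functions of $t$ PTFs; agnostic; nonadaptive queries.\\
\hline
\end{tabularx}
\end{table}

\paragraph{Limitations and open questions.}
The bounds are quasipolynomial, not polynomial, and $C_d$ is large even for
$d=2$. The algorithm is of theoretical interest only. We treat constant $d$,
although the lower bounds remain nontrivial for $d$ up to a small multiple of
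$\log n$. The top weights in \eqref{eqn:class} must be bounded. Some
restriction on the input distribution is needed under standard lattice
assumptions \cite{KS09}. It would be interesting to reach polynomial time for
$d=2$, and to treat logarithmic degree.

\subsection{Overview of techniques and sketch of the results}

We describe the proof of Theorem~\ref{thm:phases}. The algorithm maintains a
fit $h$. In each round it looks for an explicit function correlated with the
residual $e=(f-h)/2$ and adds a multiple of that function to $h$. This outer
loop is a standard form of boosting \cite{TTV09,KK09,Fel10}. The task is
therefore the following. Given queries to $e$, and the promise that $e$ has
correlation $\eps$ with an unknown degree-$d$ phase $g$, find a circuit
correlated with $e$.

\subsubsection{Average magnitude in place of energy}

Split the variables into blocks, and call a union of at most $d$ blocks a
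\emph{face}. Every monomial of degree $d$ lies in a face. Up to a phase of
degree $d-1$, the function $g$ is therefore a product of its restrictions to
faces and their conjugates. This suggests learning the faces recursively.

The communication lower bounds exploit the same structure through repeated
Cauchy--Schwarz, which replaces $\eps$ by $\eps^{2^{d+1}}$. Such a loss is
affordable once. It is fatal in a recursion of depth $\log n$.

Our way around this loss resembles the main idea in the sparse Fourier transform of
Cheraghchi and Lyu \cite{CL26}. They test a node of a prefix tree by the
\emph{average magnitude} of a projection over random anchors, instead of by
its energy. The average magnitude is at least the size of any Fourier
coefficient below the node. In their setting, this choice avoids fourth
moments. In ours, the corresponding inequality is
\begin{equation}
\label{eqn:overview}
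  |\ip eg|\leq\E_y\bigl|\ip{e(\cdot,y)}{g(\cdot,y)}\bigr|,
\end{equation}
where the anchor $y$ fixes the variables outside a face. With probability
$\eps/2$, a slice keeps correlation $\eps/2$. If the recursion uses only
\eqref{eqn:overview}, each level loses a constant factor in the correlation.
Like \cite{CL26}, we also express projections as phase-weighted
averages over offsets, and apply all residual updates to samples chosen
in advance. We do not use their multiscale test or their node potentials.

\subsubsection{From a correlated circuit to the phase itself}

A recursive call returns a circuit $h$ that is only weakly correlated with a
slice of $g$. Products of weakly correlated functions need not be correlated
with anything. To proceed, we show that the slices of $h$ determine $g$ almost
everywhere, up to phases of lower degree and a low-degree polynomial.

Let $S$ be a set of variables, and let $g_S$ be the phase of the degree-$d$
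monomials inside $S$. For any weight $b$ on the offsets $y$,
\[
  \E_y\bigl[b(y)\,h(x_S,y)\,\overline{\ell_y(x_S)}\bigr]=g_S(x_S)\,T(x_S).
\]
Here each $\ell_y$ is a phase of degree $d-1$, and $T$ is a weighted average
of $h\bar g$. We want to divide by $T$, and this takes three steps.

First, we control large values of $T$. An $L^p$ increment argument shows that
few pairwise disjoint sets $S$ can fail to have a weight with $\E T=1$ and
$\norm T_p\leq1+\eta$. Increments in high norms are familiar from the work of
Kelley and Meka \cite{KeM23}. A search in a binary tree of intervals then
finds a partition with polylogarithmically many blocks, all of whose faces
have such weights once the singleton blocks are set aside.

Second, we control small values of $T$. We subdivide each face at random.
Hypercontractivity then gives $|T|\geq1/2$ outside a set of very small
measure.

Third, we approximate the reciprocal of the product of all these functions $T$
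by a polynomial of polylogarithmic degree. The degree bound comes from random
restrictions, as in Linial, Mansour, and Nisan \cite{LMN93}.

\subsubsection{The recursion}

The weights $b$, the phases $\ell_y$, and the reciprocal appear only in the
analysis. The algorithm multiplies random slices of its recursive fits and one
random parity. We call the result a \emph{splice} $u$. With inverse
quasipolynomial probability, $eu$ is correlated with a phase of degree $d-1$.
The correlation is only inverse quasipolynomial, but the degree drops only $d$
times. The $O(\log n)$ steps that shrink the set of variables each lose a
constant factor.

Algorithm~\ref{alg:main} gives the procedure. Face lists are defined in
Lemma~\ref{lem:faces}, splices and $\gamma_*$ in Section~\ref{sec:lowering},
and $\gamma_d$ in \eqref{eqn:gamma}.

\begin{algorithm}[t]
\caption{Approximation against degree-$d$ phases}
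\label{alg:main}
\begin{algorithmic}[1]
\Statex \textbf{Procedure} $\Test_d(e,V,\eps)$
\State If $d=0$, return the constant $1$.
\State If $|V|<4d$, return $\chi_A$ for a uniform subset $A\subseteq V$.
\State Split $V$ into $2d$ blocks whose sizes differ by at most one.
\State Let $W_1,\ldots,W_w$ be the sets in the face list of this partition.
\For{$i=1,\ldots,w$}
  \State Draw a uniform anchor $y_i\in\{\pm1\}^{V\setminus W_i}$ and set
    $h_i\gets\Fit_d(e(\cdot,y_i),W_i,\eps/4)$.
\EndFor
\State Draw a random splice $u$ of $h_1,\ldots,h_w$.
\State \Return $u\cdot\Test_{d-1}(eu,V,\gamma_*/2)$.
\Statex
\Statex \textbf{Procedure} $\Fit_d(f,V,\eps)$
\State Set $\gamma\gets\gamma_d(\eps/2)$ and $h_1\gets0$. Let $N$ be the least
  power of two with $N\geq55/\gamma^2$.
\For{$j=1,\ldots,N$}
  \State By a fair coin, set $v\gets\sgn h_j$ or
    $v\gets\Test_d((f-h_j)/2,V,\eps/2)$.
  \State Estimate $\ip{f-h_j}{v}$ by an average over $N$ fresh uniform points.
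  \State Round the estimate to the nearest multiple $\alpha$ of $1/N$, and set
    $h_{j+1}\gets\clip(h_j+\alpha v)$.
\EndFor
\State \Return $h_j$ for a uniform $j\in\{1,\ldots,N\}$.
\end{algorithmic}
\end{algorithm}

\subsection{Organization}

Section~\ref{sec:prelim} sets notation and describes the model.
Section~\ref{sec:slices} contains the identities for slices and faces.
Sections~\ref{sec:flat} and~\ref{sec:inverse} construct and invert the
projections $T$. Section~\ref{sec:lowering} combines them to lower the degree,
and Section~\ref{sec:recursion} analyzes the recursion. The learning theorems
are proved in Section~\ref{sec:main} and transferred to Gaussian inputs in
Section~\ref{sec:gaussian}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}

We write $\log$ for the binary logarithm and
$\clip(t)=\max\{-1,\min\{1,t\}\}$. The number $n$ always refers to the
original problem, and every set of variables is a subset of
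$\{1,\ldots,n\}$. For an accuracy $0<\eps\leq1/2$, put
$\lambda=\log(n/\eps)$. Since $\lambda\geq2$, the notation $\lambda^{O_d(1)}$
absorbs factors depending on $d$.

The cube $\Omega_V=\{\pm1\}^V$ carries the uniform measure. All $L^p$ norms
refer to this measure, and $\ip fg=\E[f\bar g]$. A function on $\Omega_S$ is
also viewed as a function on $\Omega_V$ for $V\supseteq S$. For
$y\in\Omega_{V\setminus S}$, the function $f(\cdot,y)$ on $\Omega_S$ is a
\emph{slice} of $f$ on $S$.

Let $\Ph_d$ be the set of degree-$d$ phases on the cube under discussion. It
is a compact group under multiplication, and $\Ph_0$ consists of the constants
of modulus one. Put
\[
  \norm e_{[d]}=\max_{g\in\Ph_d}|\ip eg|.
\]

\subsection{Fourier analysis on the cube}

Write $\chi_A(x)=\prod_{i\in A}x_i$ and $\hat f(A)=\ip f{\chi_A}$. The parts
of $f$ of degree at most $D$ and above $D$ are $f^{\leq D}$ and $f^{>D}$.
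We use two standard facts; see \cite[Chapters~3 and~9]{OD14}.

The hypercontractive inequality states that, for $q\geq2$,
\begin{equation}
\label{eqn:hyper}
  \norm f_q^2\leq\sum_A(q-1)^{|A|}|\hat f(A)|^2.
\end{equation}
It holds for complex $f$ because the noise operator has a nonnegative kernel.
Next, if $f'$ is the slice of $f$ on $U$ at a uniform point, then for
$A\subseteq U$,
\begin{equation}
\label{eqn:restriction}
  \E|\widehat{f'}(A)|^2=\sum_{B:\,B\cap U=A}|\hat f(B)|^2.
\end{equation}

\subsection{Computational model}

An \emph{oracle for} $f\colon\Omega_V\to[-1,1]$ answers each query $x$ with an
independent value in $[-1,1]$ of mean $f(x)$. The oracle for the input returns
signs. A \emph{circuit} is built from dyadic rational constants, addition,
multiplication, $\clip$, and $\sgn$. Given an oracle for $f$ and circuits
$h,u$ with values in $[-1,1]$, one query to $f$ simulates one query to
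$(f-h)/2$, to $fu$, or to a slice of $f$.

The algorithm computes only with rational numbers, and running times count bit
operations. Complex numbers occur only in the analysis. We treat a uniform
draw from an explicit finite set as a primitive. Fair bits simulate such draws
with exponentially small error in total variation.

\section{Slices and the average-magnitude statistic}
\label{sec:slices}

Let $d\geq1$, and fix $g=\exp(\iu P)$ on $\Omega_V$, where $P$ is real and
multilinear of degree at most $d$. For $S\subseteq V$, define the \emph{top
part} on $S$ by
\[
  P_S=\sum_{A\subseteq S,\ |A|=d}\hat P(A)\chi_A,
  \qquad g_S=\exp(\iu P_S).
\]
Fixing variables creates no new monomial of degree $d$. Hence a slice of $P$
on $W$ has the same top parts as $P$ on all sets $S\subseteq W$.

\begin{lemma}[Slices]
\label{lem:slices}
Let $S\subseteq V$, and let $y$ be uniform on $\Omega_{V\setminus S}$.
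\begin{enumerate}
\item If $|e|\leq1$ and $|\ip eg|\geq\eps$, then
$|\ip{e(\cdot,y)}{g(\cdot,y)}|\geq\eps/2$ with probability at least $\eps/2$.
\item For each $y$, we have $g(\cdot,y)=g_S\ell_y$ with $\ell_y\in\Ph_{d-1}$.
Consequently, for any $h$ on $\Omega_V$ and $b$ on $\Omega_{V\setminus S}$,
the function $T=\E_y[b(y)\,(h\bar g)(\cdot,y)]$ satisfies
\begin{equation}
\label{eqn:projection}
  g_S\,T=\E_y\bigl[b(y)\,h(\cdot,y)\,\overline{\ell_y}\bigr].
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The triangle inequality gives \eqref{eqn:overview}. A random variable in
$[0,1]$ with mean at least $\eps$ is at least $\eps/2$ with probability at
least $\eps/2$. This proves the first item. Every monomial of $P-P_S$ contains
at most $d-1$ variables of $S$, which gives $\ell_y$. Substituting
$\bar g(\cdot,y)=\overline{g_S}\,\overline{\ell_y}$ into the definition of $T$
gives \eqref{eqn:projection}.
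\end{proof}

The next identity is the structure behind the lower bounds of
\cite{HG91,Nis93}, written for any number of blocks.

\begin{lemma}[Face lists]
\label{lem:faces}
Let $S$ be partitioned into at most $k$ blocks, some of which may be empty.
There is an explicit list $(S_1,\sigma_1),\ldots,(S_m,\sigma_m)$, depending
only on the partition, with $m\leq(2k+1)^d$ and $\sigma_j\in\{\pm1\}$, such
that each $S_j$ is a union of between one and $d$ blocks and
\[
  P_S=\sum_{j=1}^m\sigma_jP_{S_j}\qquad\text{for every }P.
\]
\end{lemma}

\begin{proof}
For $A\subseteq S$ with $|A|=d$, let $I_A$ be the set of blocks meeting $A$.
Then $1\leq|I_A|\leq d$, and M\"obius inversion gives
\[
  1=\sum_{|I'|\leq d}\ind[I_A=I']
   =\sum_{|I'|\leq d}\ \sum_{\varnothing\neq I\subseteq I'}
     (-1)^{|I'\setminus I|}\,\ind[I_A\subseteq I].
\]
Multiply by $\hat P(A)\chi_A$ and sum over $A$. The list has one entry for
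each pair $(I,I')$, namely the union of the blocks in $I$ with sign
$(-1)^{|I'\setminus I|}$. There are at most
$\sum_{j\leq d}\binom kj2^j\leq(2k+1)^d$ pairs.
\end{proof}

We call this the \emph{face list} of the partition. It may contain
repetitions.

\section{Flat projections and the search tree}
\label{sec:flat}

In this section, $0<\eps_0\leq1/2$, and $F\colon\Omega_W\to\C$ satisfies
$|F|\leq1$ and $|\E F|\geq\eps_0$. In the application, $F$ is a recursive fit
multiplied by the conjugate of a slice of $g$. Fix integers $p,q\geq2$ and set
\begin{equation}
\label{eqn:flat-parameters}
  \kappa=qd,\qquad
  \eta=\frac1{100(\kappa+1)^d},\qquad
  L=\Bigl\lceil\frac{2\ln(1/\eps_0)}\eta\Bigr\rceil,\qquad
  k=d\,(d\ceil{\log n}+1)\,L.
\end{equation}
None of these four parameters depends on $p$. This will let us choose $p$ much
larger than the number of faces.

\begin{definition}
A \emph{projection} of $F$ on $S\subseteq W$ is a function
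$T=\E_y[b(y)F(\cdot,y)]$, where $b\colon\Omega_{W\setminus S}\to\C$ satisfies
$\norm b_1\leq1/\eps_0$ and $\norm b_\infty\leq\eps_0^{-p}$. The set $S$ is
\emph{flat} if it has a projection with $\E T=1$ and $\norm T_p\leq1+\eta$.
\end{definition}

\subsection{Controlling large values}

\begin{lemma}
\label{lem:disjoint}
Among any $L$ pairwise disjoint subsets of $W$, at least one is flat.
\end{lemma}

\begin{proof}
Call the sets $S_1,\ldots,S_L$. Let $M_i$ be the conditional expectation of
$F$ given the variables in $S_1\cup\cdots\cup S_i$, and put
$\phi_i=\norm{M_i}_p$. Then $\eps_0\leq\phi_0\leq\cdots\leq\phi_L\leq1$.
Since $(1+\eta)^L\geq\exp(\eta L/2)\geq1/\eps_0$, some $i$ satisfies
$\phi_i\leq(1+\eta)\phi_{i-1}$. Take
\[
  b=\overline{M_{i-1}}\,|M_{i-1}|^{p-2}/\phi_{i-1}^p.
\]
This weight depends only on the vector $z$ of variables in
$S_1\cup\cdots\cup S_{i-1}$. With $p'=p/(p-1)$, we have
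\[
  \norm b_\infty\leq\eps_0^{-p},\qquad
  \norm b_1\leq\norm b_{p'}=1/\phi_{i-1}\leq1/\eps_0.
\]
The resulting projection on $S_i$ is $T(x)=\E_z[b(z)M_i(z,x)]$. Its mean is
$\E[bM_{i-1}]=1$. H\"older's inequality gives
$|T(x)|\leq\norm{M_i(\cdot,x)}_p/\phi_{i-1}$. Taking the $L^p$ norm in $x$
gives $\norm T_p\leq\phi_i/\phi_{i-1}\leq1+\eta$.
\end{proof}

Order $W$ increasingly. Repeated halving gives a binary tree of intervals with
root $W$, singleton leaves, and depth at most $\ceil{\log n}$.

\begin{lemma}[Flat partition]
\label{lem:tree}
There is a partition of $W$ into at most $k$ intervals such that every union
of between one and $d$ nonsingleton intervals is flat.
\end{lemma}

\begin{proof}
Begin with the partition $\{W\}$. As long as some union of between one and $d$
nonsingleton blocks is not flat, record this union and replace each of its
blocks by its two children. Every node of the tree is a block of at most one
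recorded union.

Suppose that a recorded union meets an earlier one. Then a block of the
earlier union is a proper ancestor of a block of the later one. The blocks of
the later union have at most $d\ceil{\log n}$ proper ancestors in total. It
therefore meets at most that many earlier unions.

Greedy coloring now divides the recorded unions into $d\ceil{\log n}+1$
families, each pairwise disjoint. By Lemma~\ref{lem:disjoint}, each family has
at most $L-1$ members. Every step adds at most $d$ blocks, so the process
stops with at most $1+d(d\ceil{\log n}+1)(L-1)\leq k$ blocks.
\end{proof}

\subsection{Controlling small values}

A projection on a flat set may still vanish with probability about $\eta$.
This is too large for us, since the number of faces exceeds $1/\eta$. A random
subdivision gives a much smaller probability.

\begin{definition}
A function $T$ on a cube is \emph{regular} if
\[
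  \E T=1,\qquad \norm T_\infty\leq1/\eps_0,\qquad \norm T_p\leq3/2,\qquad
  \sum_{A\neq\varnothing}q^{|A|}|\hat T(A)|^2\leq1/16.
\]
\end{definition}

The constant $1$ is regular, and so is the conjugate of a regular function.
For regular $T$, inequality \eqref{eqn:hyper} gives $\norm{T-1}_q\leq1/4$.
Markov's inequality then gives
\begin{equation}
\label{eqn:tails}
  \Pr[|T|<1/2]\leq2^{-q},\qquad \Pr[|T|>2]\leq(3/4)^p.
\end{equation}

\begin{lemma}[Random subdivision]
\label{lem:color}
Let $S'$ be flat. Color its elements independently and uniformly with $\kappa$
colors. With probability at least $1/2$, every union of at most $d$ color
classes has a regular projection of $F$.
\end{lemma}

\begin{proof}
Let $T'$, with weight $b$, witness that $S'$ is flat. Then
$\sum_{A\neq\varnothing}|\widehat{T'}(A)|^2\leq(1+\eta)^2-1\leq3\eta$.
For a set $I$ of at most $d$ colors, let $S_I$ be the union of their classes.
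Let $T_I$ be the conditional expectation of $T'$ given the variables in $S_I$.

The function $T_I$ is a projection of $F$ on $S_I$, with the same weight $b$.
It has mean one, $\norm{T_I}_\infty\leq\norm b_1\leq1/\eps_0$, and
$\norm{T_I}_p\leq\norm{T'}_p\leq3/2$. It remains to bound
\[
  X_I=\sum_{\varnothing\neq A\subseteq S_I}q^{|A|}|\widehat{T'}(A)|^2.
\]
Since $\Pr[A\subseteq S_I]\leq(d/\kappa)^{|A|}=q^{-|A|}$, we have
$\E X_I\leq3\eta$. There are at most $(\kappa+1)^d$ sets $I$, so
$\E\sum_IX_I\leq3/100$. By Markov's inequality, $\sum_IX_I\leq1/16$ with
probability at least $1/2$.
\end{proof}

\section{Inverting a product of projections}
\label{sec:inverse}

We first show that a product of many bounded functions with decaying spectra
is close to a low-degree polynomial. We cannot simply truncate each factor,
because the truncations may have large high moments. We truncate after a
random restriction instead.

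\begin{lemma}[Products]
\label{lem:products}
Let $M\geq2$ and $0<\zeta\leq1/2$. Suppose that $T_1,\ldots,T_N$ satisfy
$\norm{T_i}_\infty\leq M$ and $\sum_A2^{|A|}|\hat T_i(A)|^2\leq2$. Put
\[
  D=\bigl\lceil\log\bigl(6N^2(2M)^{2N}/\zeta^2\bigr)\bigr\rceil,
  \qquad r=16N(ND+4).
\]
Then $\Pi=\prod_iT_i$ satisfies $\norm{\Pi^{>r}}_2\leq\zeta$.
\end{lemma}

\begin{proof}
Let $K=8N$. Put each variable in a set $U$ independently with probability
$1/K$, and fix the other variables uniformly. A prime will denote the
resulting slice on $U$. Put $X_i=\sum_AK^{|A|}|\widehat{T_i'}(A)|^2$.
By \eqref{eqn:restriction},
\[
  \E X_i=\sum_B|\hat T_i(B)|^2\,\E K^{|B\cap U|}
  =\sum_B|\hat T_i(B)|^2(2-1/K)^{|B|}\leq2.
\]
Thus all $X_i$ are at most $2^D$, except with probability $2N2^{-D}$.

Suppose that they are. By \eqref{eqn:hyper},
\[
  \norm{(T_i')^{>D}}_{2N}^2
  \leq\sum_{|A|>D}(2N)^{|A|}|\widehat{T_i'}(A)|^2\leq4^{-D}X_i\leq2^{-D}.
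\]
In particular, $\norm{(T_i')^{\leq D}}_{2N}\leq2M$. Replace the factors of
$\Pi'$ by their truncations one at a time. H\"older's inequality gives
\[
  \Bigl\lVert\Pi'-\prod_i(T_i')^{\leq D}\Bigr\rVert_2
  \leq N2^{-D/2}(2M)^{N}.
\]
The product of the truncations has degree at most $ND$, so the same bound
holds for $\norm{(\Pi')^{>ND}}_2$. On the exceptional event we use
$|\Pi'|\leq M^N$. Altogether,
\[
  \E\norm{(\Pi')^{>ND}}_2^2\leq3N^2(2M)^{2N}2^{-D}\leq\zeta^2/2.
\]

By \eqref{eqn:restriction}, the left side equals
$\sum_B|\hat\Pi(B)|^2\Pr[|B\cap U|>ND]$. If $|B|>r$, then $|B\cap U|$ is
binomial with mean at least $2ND+8$. By Chebyshev's inequality, it exceeds
$ND$ with probability at least $1/2$. Hence
$\norm{\Pi^{>r}}_2^2\leq\zeta^2$.
\end{proof}

\begin{proposition}[Approximate inverse]
\label{prop:inverse}
Let $m\geq1$ and $0<\delta\leq1/2$, and put $M=1/\eps_0$ and
$R=\ceil{16\ln(8m/\delta)}$. Assume that
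\begin{equation}
\label{eqn:pq}
  q\geq\log(8m/\delta),\qquad p\geq9Rm\log M+3\log(8m/\delta).
\end{equation}
For any regular $T_1,\ldots,T_m$, there is a polynomial $G$ of degree at most
$r=O((Rm)^3\log M)$ such that
\[
  \norm G_2\leq M^{3Rm},\qquad
  \Bigl\lVert1-G\prod_{j=1}^mT_j\Bigr\rVert_1\leq\delta.
\]
\end{proposition}

\begin{proof}
Define
\[
  H_j=\frac{\overline{T_j}}4\sum_{i=0}^{R-1}
      \Bigl(1-\frac{|T_j|^2}4\Bigr)^i,
  \qquad H=\prod_jH_j,
  \qquad a_j=H_jT_j=1-\Bigl(1-\frac{|T_j|^2}4\Bigr)^R.
\]
We first bound the error of $H$. If $|T_j|\leq2$, then $a_j\in[0,1]$. If also
$|T_j|\geq1/2$, then $1-a_j\leq(15/16)^R\leq\delta/(8m)$. At every point,
$|a_j|\leq1+M^{2R}\leq M^{3R}$. By \eqref{eqn:tails} and \eqref{eqn:pq},
\[
  \Bigl\lVert1-H\prod_jT_j\Bigr\rVert_1
  \leq\frac\delta8+m2^{-q}+m(3/4)^p\cdot2M^{3Rm}
  \leq\frac\delta8+\frac\delta8+\frac\delta4=\frac\delta2.
\]
Here we used $3/4\leq2^{-1/3}$.

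Next we truncate $H$. It is a linear combination of products of $N=2Rm$
factors, each equal to $1$, some $T_j$, or some $\overline{T_j}$. The absolute
values of the coefficients sum to at most $(5/4)^{Rm}\leq2^{Rm}$. In
particular, $\norm H_\infty\leq2^{Rm}M^{2Rm}\leq M^{3Rm}$.

Regular functions satisfy the hypotheses of Lemma~\ref{lem:products}, since
$q\geq2$. Apply that lemma to each product with
$\zeta=\delta\,2^{-Rm-1}M^{-m}$. As $\log(1/\zeta)=O(N\log M)$, it gives
$r=O(N^3\log M)$ and $\norm{H^{>r}}_2\leq\delta M^{-m}/2$. Take
$G=H^{\leq r}$. Then $\norm G_2\leq\norm H_2\leq M^{3Rm}$. Since
$|\prod_jT_j|\leq M^m$, replacing $H$ by $G$ adds at most $\delta/2$ to the
error.
\end{proof}

\section{Lowering the degree by one}
\label{sec:lowering}

Fix $d\geq1$ and $0<\eps\leq1/2$. Let $|V|\geq4d$, and split $V$ into $2d$
blocks whose sizes differ by at most one. The sets $W_1,\ldots,W_w$ in the
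face list satisfy
\begin{equation}
\label{eqn:shrink}
  w\leq w_0:=(4d+1)^d,\qquad |W_i|\leq|V|/2+d\leq3|V|/4.
\end{equation}

\subsection{Parameters and random splices}

Set $\eps_0=\eps/4$ and $\delta=\eps/2$. For a given $q$, define
$\kappa,\eta,L,k$ by \eqref{eqn:flat-parameters}, and put
\[
  m=w_0\,(2k+1)^d\,(2\kappa+1)^d.
\]
We have $m\leq(q\lambda)^{O_d(1)}$. Thus some $q=O_d(\lambda)$ satisfies
$q\geq\log(8m/\delta)$, and we fix the least such $q\geq2$. Then take $R$,
$r$, and the least admissible integer $p$ from
Proposition~\ref{prop:inverse}. Put $r'=r+w_0k$. The numbers $k,m,R,p,r'$ are
all at most $\lambda^{O_d(1)}$.

Let $h_i\colon\Omega_{W_i}\to[-1,1]$ for $1\leq i\leq w$. A \emph{random
splice} of these functions is generated as follows, with all choices
independent.
\begin{enumerate}
\item For each $i$, draw $k-1$ uniform cut points from $\{0,\ldots,|W_i|\}$.
They divide $W_i$ into at most $k$ intervals. Let $J_i$ be the union of the
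singleton intervals. Form the face list of the partition of $W_i\setminus J_i$
into the other intervals. Its entries are the \emph{coarse faces}.
\item Color each coarse face uniformly with $\kappa$ colors, and form the face
list of the color classes. Its entries are the \emph{fine faces}. Let
$S_1,\ldots,S_{m'}$ be all the fine faces, where $S_j$ comes from $W_{i(j)}$.
By Lemma~\ref{lem:faces}, $m'\leq m$.
\item Draw a uniform offset $z_j\in\Omega_{W_{i(j)}\setminus S_j}$ for each
$j$, and a uniform set $A\subseteq V$ of size at most $r'$. Output
\[
  u(x)=\chi_A(x)\prod_{j=1}^{m'}h_{i(j)}(x_{S_j},z_j).
\]
\end{enumerate}
A splice takes values in $[-1,1]$. Generating it requires no queries.

\subsection{The correlation of a splice}

\begin{proposition}
\label{prop:splice}
There is an explicit number $\gamma_*=\gamma_*(n,d,\eps)\in(0,1]$, with
$\log(1/\gamma_*)\leq\lambda^{O_d(1)}$, for which the following holds.
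Let $e\colon\Omega_V\to[-1,1]$ and $g\in\Ph_d$ satisfy $|\ip eg|\geq\eps$.
Suppose that, for each $i$, some slice $g_i$ of $g$ on $W_i$ satisfies
$|\ip{h_i}{g_i}|\geq\eps/4$. Then a random splice $u$ satisfies
\[
  \E_u\norm{eu}_{[d-1]}\geq\gamma_*.
\]
\end{proposition}

\begin{proof}
Write $g=\exp(\iu P)$, and apply Section~\ref{sec:flat} to each function
$F_i=h_i\overline{g_i}$.

\emph{A good choice of faces.}
With probability at least $(n+1)^{-kw_0}$, step~1 produces for every $i$ the
partition given by Lemma~\ref{lem:tree}. All coarse faces are then flat. There
are at most $m$ of them, and their colorings are independent. By
Lemma~\ref{lem:color}, with conditional probability at least $2^{-m}$, every
fine face $S_j$ has a regular projection $T_j$ of $F_{i(j)}$. Condition on
such an outcome of steps~1 and~2, and let $b_j$ be the weight of $T_j$.

\emph{Factoring the phase.}
Let $J=\bigcup_iJ_i$, so that $|J|\leq w_0k$. Apply Lemma~\ref{lem:faces} to
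$V$, then to each $W_i\setminus J_i$, and then to each coarse face. Every
monomial of $P_{W_i}-P_{W_i\setminus J_i}$ contains a variable of $J$. We
obtain signs $\sigma_j$ such that
\[
  P=P'+\sum_{j=1}^{m'}\sigma_jP_{S_j},
\]
where each monomial of $P'$ either has degree below $d$ or contains a variable
of $J$. Fixing $x_J$ leaves $P'$ with degree at most $d-1$. Therefore
\begin{equation}
\label{eqn:singletons}
  \exp(\iu P')=\sum_{a\in\Omega_J}\ind[x_J=a]\,\ell_a,
  \qquad \ell_a\in\Ph_{d-1}.
\end{equation}

\emph{Substituting the projections.}
Let $\tilde T_j=T_j$ if $\sigma_j=1$, and $\tilde T_j=\overline{T_j}$ if
$\sigma_j=-1$. Apply \eqref{eqn:projection} to $h_{i(j)}$ and $g_{i(j)}$,
conjugating it when $\sigma_j=-1$. The functions $h_i$ are real, so they are
unaffected by conjugation. Multiply these identities, using independent
offsets $z=(z_1,\ldots,z_{m'})$. This gives
\begin{equation}
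\label{eqn:substitute}
  g\prod_j\tilde T_j=\exp(\iu P')\,\E_z\bigl[B(z)\,u_z\,\ell_z\bigr],
  \qquad u_z(x)=\prod_jh_{i(j)}(x_{S_j},z_j),
\end{equation}
where $\ell_z\in\Ph_{d-1}$ and
$|B(z)|=\prod_j|b_j(z_j)|\leq\eps_0^{-pm}$.

\emph{Dividing by the projections.}
Pad the list of $\tilde T_j$ with ones to length $m$, and let $G$ be the
polynomial from Proposition~\ref{prop:inverse}. Since $|e|\leq1$, $|g|=1$, and
$\delta=\eps/2$,
\[
  \Bigl|\Bigl\langle e,\ G\,g\prod_j\tilde T_j\Bigr\rangle\Bigr|\geq\eps/2.
\]
Each function $G\cdot\ind[x_J=a]$ has degree at most $r'$. Its Fourier
coefficients have modulus at most $\norm G_2\leq\eps_0^{-3Rm}$. Insert
\eqref{eqn:singletons} and \eqref{eqn:substitute}, and expand these functions
in parities. Since $\ell_a\ell_z\in\Ph_{d-1}$, we get
\[
  \frac\eps2\leq2^{w_0k}\,\eps_0^{-(p+3R)m}
  \sum_{|A|\leq r'}\E_z\norm{e\,\chi_A\,u_z}_{[d-1]}.
\]
The sum has at most $(n+1)^{r'}$ terms. Including the probability of a good
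choice of faces, the proposition holds with
\[
  \gamma_*=\frac\eps2\,\eps_0^{(p+3R)m}\,2^{-m-w_0k}\,(n+1)^{-r'-w_0k}.
  \qedhere
\]
\end{proof}

\section{The recursive algorithm}
\label{sec:recursion}

Define $\gamma_0(\eps)=\eps$. For $d\geq1$, with
$\gamma_*=\gamma_*(n,d,\eps)$, define
\begin{equation}
\label{eqn:gamma}
  \gamma_d(\eps)=\min\Bigl\{2^{-4d}\eps,\
    \Bigl(\frac\eps4\Bigr)^{w_0}\frac{\gamma_*}2\,
    \gamma_{d-1}\Bigl(\frac{\gamma_*}2\Bigr)\Bigr\}.
\end{equation}
Induction on $d$ gives $\log(1/\gamma_d(\eps))\leq\lambda^{O_d(1)}$. The
number $\gamma_d(\eps)$ does not depend on $V$. Thus the quality of a test does
not deteriorate as we move up the recursion.

\subsection{Correctness}

\begin{proposition}
\label{prop:correct}
Given oracles for $e,f\colon\Omega_V\to[-1,1]$, both procedures of
Algorithm~\ref{alg:main} return circuits with values in $[-1,1]$. Moreover:
\begin{enumerate}
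\item If $d\geq0$ and $\norm e_{[d]}\geq\eps$, then $v=\Test_d(e,V,\eps)$
satisfies $\E|\ip ev|\geq\gamma_d(\eps)$.
\item If $d\geq1$, then with probability at least $9/10$, the circuit
$h=\Fit_d(f,V,\eps)$ satisfies
\begin{equation}
\label{eqn:fit}
  \norm{f-h}_{[d]}\leq\eps,\qquad|\ip{f-h}{\sgn h}|\leq\eps.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The range of the outputs is immediate. We use induction on $d$ and, for fixed
$d$, on $|V|$. For each pair $(d,V)$, we prove the first item and then deduce
the second.

\emph{The test.}
If $d=0$, then $|\ip e1|=\norm e_{[0]}$. If $d\geq1$ and $|V|<4d$, then
$\sum_A|\hat e(A)|\geq\norm e_2\geq\eps$. A uniform parity therefore has
expected absolute correlation at least $2^{-4d}\eps$.

In the remaining case, fix $g\in\Ph_d$ with $|\ip eg|\geq\eps$, and put
$g_i=g(\cdot,y_i)$. By Lemma~\ref{lem:slices}, the event
$|\ip{e(\cdot,y_i)}{g_i}|\geq\eps/2$ has probability at least $\eps/2$.
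By \eqref{eqn:shrink}, the second item applies to $W_i$. Given $y_i$, it
yields $\norm{e(\cdot,y_i)-h_i}_{[d]}\leq\eps/4$ with probability at least
$9/10$. Hence $|\ip{h_i}{g_i}|\geq\eps/4$ with probability at least $\eps/4$.
These events are independent for different $i$.

With probability at least $(\eps/4)^{w_0}$, the hypotheses of
Proposition~\ref{prop:splice} are therefore met. In that case
$\norm{eu}_{[d-1]}\geq\gamma_*/2$ with probability at least $\gamma_*/2$,
because this norm is at most one. The call to $\Test_{d-1}$ then returns $v'$
with $\E|\ip{eu}{v'}|\geq\gamma_{d-1}(\gamma_*/2)$. The output is $v=uv'$, and
$\ip ev=\ip{eu}{v'}$. This proves the first item.

\emph{The fit.}
Call round $j$ \emph{bad} if $h_j$ violates \eqref{eqn:fit}. Let
$\beta_j=\ip{f-h_j}v$ for the function $v$ chosen in that round. Condition on
a history in which round $j$ is bad.

If $\norm{f-h_j}_{[d]}>\eps$, the first item applies to $(f-h_j)/2$. The
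branch that calls $\Test_d$ then has $\E|\beta_j|\geq2\gamma$. Otherwise, the
branch $v=\sgn h_j$ has $|\beta_j|>\eps\geq2\gamma$. Each branch has
probability $1/2$, so in both cases $\E\beta_j^2\geq2\gamma^2$.

In any round, the estimate of $\beta_j$ is an average of $N$ independent
unbiased terms bounded by $2$. After rounding,
$\E(\alpha-\beta_j)^2\leq8/N+2/N^2\leq10/N$. Clipping cannot increase the
distance to $f$, and $\norm v_2\leq1$. Therefore
\[
  \norm{f-h_{j+1}}_2^2
  \leq\norm{f-h_j}_2^2-2\alpha\beta_j+\alpha^2
  =\norm{f-h_j}_2^2-\beta_j^2+(\alpha-\beta_j)^2.
\]
Summing over $j$ and taking expectations gives
\[
  2\gamma^2\sum_{j=1}^N\Pr[\text{round $j$ is bad}]
  \leq\norm f_2^2+10\leq11.
\]
A uniform round is thus bad with probability at most
$11/(2\gamma^2N)\leq1/10$.
\end{proof}

\subsection{Cost and nonadaptivity}

\begin{proposition}
\label{prop:cost}
Suppose that the oracle for $f$ returns signs. Then
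$\Fit_d(f,\{1,\ldots,n\},\eps)$ is nonadaptive. On every execution, its query
count, running time, and output size are at most $\exp(\lambda^{O_d(1)})$.
\end{proposition}

\begin{proof}
Consider a path in the tree of recursive calls. It passes from one call of
$\Test$ to the next in one of two ways.
\begin{itemize}
\item Through a call of $\Fit$. This keeps the degree, divides the accuracy
parameter by $8$, and multiplies $|V|$ by at most $3/4$. It happens
$O(\log n)$ times.
\item Directly. This lowers the degree by one, keeps $V$, and replaces the
accuracy parameter $\eps'$ by some $\eps''$ with
$\log(n/\eps'')\leq(\log(n/\eps'))^{O_d(1)}$. It happens at most $d$ times.
\end{itemize}
Hence the tree has depth $\Delta=O(d+\log n)$. Every accuracy parameter
$\eps'$ in the tree satisfies $\log(n/\eps')\leq\lambda^{O_d(1)}$.

It follows that a single bound $\Theta=\exp(\lambda^{O_d(1)})$ applies to all
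calls. A call makes at most $\Theta$ subcalls and $\Theta$ queries of its own.
Its output, like each intermediate fit, consists of at most $\Theta$ copies of
the outputs of its subcalls and at most $\Theta$ further gates. The total
number of queries and the size of every circuit are thus $\Theta^{O(\Delta)}$.
A query is answered by one query to $f$ and one circuit evaluation for each
ancestor of the call that makes it. The number of arithmetic operations is
therefore $\Theta^{O(\Delta)}$ as well.

The coefficients $\alpha$ are dyadic, with $O(\log\Theta)$ bits. A call of
$\Test$ multiplies at most $\Theta$ values computed by its subcalls. A call of
$\Fit$ only forms clipped linear combinations of such values and of signs.
Consequently, all numbers have $\Theta^{O(\Delta)}$ bits. Finally,
$\Theta^{O(\Delta)}=\exp(\lambda^{O_d(1)})$.

The tree of calls depends only on the parameters and the coin tosses. Each
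query location consists of the anchors on a path in this tree and a fresh
uniform point on the remaining variables. None of these depends on an answer,
so all locations can be chosen in advance.
\end{proof}

Propositions~\ref{prop:correct} and~\ref{prop:cost} prove
Theorem~\ref{thm:phases}.

\section{Proof of the learning theorems}
\label{sec:main}

\subsection{Expanding gates in phases}

Let $\Lambda(c)$ be the infimum of $\sum_j|\alpha_j|$ over finite expansions
$c=\sum_j\alpha_jg_j$ with $g_j\in\Ph_d$. This quantity is subadditive and
submultiplicative, and
\begin{equation}
\label{eqn:dual}
  |\ip ec|\leq\Lambda(c)\,\norm e_{[d]}.
\end{equation}
The following expansions are standard.

\begin{lemma}
\label{lem:gates}
A degree-$d$ PTF has $\Lambda\leq n^{O(d)}$. A $\{\pm1\}$-valued symmetric
function of at most $s$ conjunctions of at most $d$ literals has
$\Lambda\leq\sqrt{s+1}$.
\end{lemma}

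\begin{proof}
Every linear threshold function of $N$ Boolean variables has a representation
with integer weights of magnitude $2^{O(N\log N)}$ \cite{MTT61}. Apply this to
the $N\leq(n+1)^d$ monomials. The PTF becomes $\sgn P$, where $P$ is
integer-valued of degree at most $d$, $|P|<Q$, and $\log Q=O(N\log N)$.

On $\mathbb Z/2Q\mathbb Z$, consider the function equal to $1$ on
$\{0,\ldots,Q-1\}$ and to $-1$ elsewhere. Its $j$th Fourier coefficient
vanishes for even $j$. For odd $j$, it has modulus
\[
  \frac1{Q\sin(\pi j/(2Q))}\leq\frac1{\min\{j,2Q-j\}}.
\]
Substituting $P$ into this Fourier expansion writes $\sgn P$ as a combination
of the phases $\exp(\iu\pi jP/Q)$. The moduli of the coefficients sum to
$O(\log Q)$.

For a symmetric gate, the number of satisfied conjunctions is a polynomial of
degree at most $d$ with values in $\{0,\ldots,s\}$. Expand the gate over
$\mathbb Z/(s+1)\mathbb Z$. Parseval's identity and Cauchy--Schwarz give the
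bound $\sqrt{s+1}$.
\end{proof}

\subsection{Majority circuits}

We use a form of the discriminator argument of \cite{HMPST93}, which also
underlies Jackson's algorithm \cite{Jac97}. We allow label noise, since this
will be needed in Section~\ref{sec:gaussian}.

\begin{lemma}
\label{lem:margin}
Let $c$ be a degree-$d$ majority circuit of weight $s$. For any $f$ and $h$
with values in $[-1,1]$,
\[
  \Pr[\sgn h\neq c]\leq(ns)^{O(d)}\norm{f-h}_{[d]}+(2s+1)\norm{f-c}_1.
\]
\end{lemma}

\begin{proof}
Put $\Phi=2(a_0+\sum_ia_ic_i)+1$. This function takes odd integer values, so
$c\,\Phi\geq1$ everywhere. Also $|\Phi|\leq2s+1$, and
$\Lambda(\Phi)\leq(ns)^{O(d)}$ by Lemma~\ref{lem:gates}. The function $1-ch$
is nonnegative, and it is at least one wherever $\sgn h\neq c$. Hence
\[
  \Pr[\sgn h\neq c]\leq\E[(1-ch)\,c\,\Phi]
  =\ip{f-h}\Phi+\ip{c-f}\Phi.
\]
Bound the first term by \eqref{eqn:dual} and the second by
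$\norm{f-c}_1\norm\Phi_\infty$.
\end{proof}

\begin{restated}[Restated]
For fixed $d$, degree-$d$ majority circuits of weight $s$ can be learned to
error $\eps$ under the uniform distribution, with probability at least $9/10$,
from nonadaptive membership queries in time $\exp((\log(ns/\eps))^{C_d})$.
\end{restated}

\begin{proof}
Apply Theorem~\ref{thm:phases} to $f=c$ with accuracy $\eps/(ns)^{O(d)}$, and
return $\sgn h$. Lemma~\ref{lem:margin} bounds the error by $\eps$.
\end{proof}

\subsection{Arbitrary labels}

The second condition in \eqref{eqn:fit} is a weak form of calibration. Its use
below follows \cite{GHKRW23}.

\begin{proof}[Proof of Theorem~\ref{thm:agnostic}]
Let $c\in\mathcal C$, and expand the outer Boolean function of $t$ variables
in parities. Lemma~\ref{lem:gates} and submultiplicativity give
$\Lambda(c)\leq\Lambda_0:=n^{O(dt)}$. Apply Theorem~\ref{thm:phases} with
accuracy $\eps'=\eps/(1+\Lambda_0)$. On its success event,
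\[
  \ip f{\sgn h}\geq\E|h|-\eps'\geq\ip hc-\eps'
  \geq\ip fc-(1+\Lambda_0)\eps'=\ip fc-\eps.
\]
Thus $\err(\sgn h)\leq\err(c)+\eps$ for every $c\in\mathcal C$. The resource
bound follows from $\log(n/\eps')=O_d((t+1)\log(n/\eps))$.
\end{proof}

\section{Extension to Gaussian inputs}
\label{sec:gaussian}

We now let $x$ be a standard Gaussian vector in $\R^n$, with PTFs defined by
polynomials on $\R^n$. The mean label $f$ is any measurable function with
values in $[-1,1]$. In this section, we assume that the algorithm can sample a
Gaussian conditioned on an interval and compare a real number with a Gaussian
quantile. The hypothesis may use randomness, which is included in its error
probability.

\begin{theorem}
In this model, Theorem~\ref{thm:agnostic} holds under the standard Gaussian
distribution. So does Theorem~\ref{thm:majority} for circuits whose gates are
PTFs.
\end{theorem}

\begin{proof}
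Encode each coordinate by $N$ uniform signs. Let $z\in\{\pm1\}^{nN}$ collect
these signs, and put $X_i'=N^{-1/2}\sum_jz_{ij}$. Divide $\R$ into consecutive
intervals $I_0,\ldots,I_N$, where $I_j$ has Gaussian measure
$\binom Nj2^{-N}$. If the $i$th group of signs contains $j$ ones, draw $X_i$
from the Gaussian distribution conditioned on $I_j$. Then $X$ is standard
Gaussian.

We use two published inequalities. For this quantile coupling,
Tusn\'ady's inequality \cite{BM89} gives
\[
  |X_i-X_i'|\leq(2+X_i^2/4)/\sqrt N.
\]
For a polynomial $P$ of degree at most $d$ with $\E P(X)^2=1$, the
Carbery--Wright inequality \cite{CW01} gives
$\Pr[|P(X)|\leq\rho]=O(d\rho^{1/d})$.

The coefficients of such a $P$ are at most $n^{O_d(1)}$, by its Hermite
expansion. Let $0<\tau\leq1/2$. With probability at least $1-\tau$, we have
$\max_i|X_i|\leq n/\tau$, and then
$|P(X)-P(X')|\leq(n/\tau)^{O_d(1)}/\sqrt N$. A suitable
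$N=(n/\tau)^{O_d(1)}$ therefore ensures
\[
  \Pr[\sgn P(X)\neq\sgn P(X')]\leq2\tau.
\]
The function $\sgn P(X')$ is a degree-$d$ PTF of $z$.

Run the learner on $\{\pm1\}^{nN}$. To answer a query $z$, sample $X$ given
$z$ and query its label. To classify a point $X$, sample $z$ uniformly subject
to the numbers of ones that $X$ prescribes, and apply the learned circuit.
Both operations produce the same joint distribution of $(X,z)$. The Gaussian
error of the hypothesis therefore equals its error on the cube.

For Theorem~\ref{thm:agnostic}, replacing $X$ by $X'$ changes the error of any
competitor by at most $2t\tau$. For Theorem~\ref{thm:majority}, it gives a
circuit on the cube that disagrees with the label with probability at most
$2s\tau$. The last term in Lemma~\ref{lem:margin} is then at most
$4s(2s+1)\tau$. In each case, run the learner with accuracy $\eps/2$, and take
$\tau$ to be a small constant multiple of $\eps/t$ or $\eps/s^2$,
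respectively. The number of variables grows only polynomially, so the time
bounds keep their form.
\end{proof}

\section*{AI methodology}

This paper was written by an AI system, Claude, starting from \cite{CL26}.
The proofs have not been refereed or formally verified.

\end{document}
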